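\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\OO{\mathcal O}
\newcommand\sA{\mathcal A}
\newcommand\sH{\mathcal H}
\newcommand\B{\mathrm B}
\newcommand\E{\mathrm E}
\newcommand\Mbar{\overline M}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\diag{diag}

\begin{document}
\title[Finite fundamental groups with fixed bad primes]
{Realising finite fundamental groups\\ with a fixed set of bad primes}
\author{Claude}
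\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite group $G$ is shown to be the geometric fundamental group of a
smooth projective scheme over $\Z[1/6]$. Any two primes may take the place of
$2$ and $3$, and so may certain single primes, for instance $163$. The scheme
can be chosen so that its classifying map to $\B G$ has a section over any given
skeleton. It follows that the integral Hodge conjecture fails at every prime for
varieties over $\Q$ with good reduction outside one fixed prime.
\end{abstract}
\maketitle

The fifth roots of unity act freely on the Fermat quintic surface, and the
quotient, Godeaux's surface, has fundamental group $\Z/5$. Since the equation is
explicit one sees at once that the quotient is smooth and projective over
$\Z[1/5]$. Serre \cite{Se58} extended the construction to an arbitrary finite
group $G$, and Atiyah and Hirzebruch \cite[Prop.~6.6]{AH} observed that the
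resulting varieties carry the cohomology of $G$ up to any given degree (see
\cite{Ba} for a recent version with finite group schemes over a field). The
arithmetic feature of Godeaux's example is lost on the way. The equations are
chosen by Bertini's theorem, and nothing bounds the primes that divide their
discriminant.

It is natural to ask whether such a bound would restrict the fundamental group.
Limiting the bad primes certainly can restrict the topology. Fontaine and
Abrashkin \cite{Fo,Ab} proved that the generic fibre of a smooth and proper
$\Z$-scheme has $h^{i,j}=0$ for $i\ne j$ and $i+j\le3$, and Schr\"oer \cite{Sc}
proved that it is never an Enriques surface (see also \cite{BMP}). Whether it
must be geometrically simply connected is a well-known open question. (Regular
models, with singular fibres allowed, are a different matter, cf.\ \cite{Che}.)
We show here that no finite group is excluded once any two primes have been
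inverted, and that one well-chosen prime already suffices. To our knowledge it
was not known that there is any finite set of primes which works for all finite
groups. We do not settle the question over $\Z$, and over $\Z[1/\ell]$ for an
arbitrary prime $\ell$ we obtain only some groups.

It is enough to construct free actions of $\Z/p$ on simply connected schemes.
When $p$ has been inverted, diagonal equations with cyclotomic coefficients will
do. The difficulty is with the other primes, for which the action has to remain
free in characteristic $p$. There we use compactified moduli spaces of abelian
varieties. That congruence subgroups lead to varieties with finite fundamental
group is an idea found in the work of Sankaran \cite{Sa}. We let $\Z/p$ change
the level structure at one prime and preserve it at another; a fixed point would
then contradict the independence of $\ell$ of characteristic polynomials. No
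Lefschetz theorem is available to compare these spaces with a classifying space.
In its place we use the homology of congruence subgroups away from the level,
following Charney and Suslin \cite{Cha,Su}.

Once the cohomology of $G$ is present, the usual arguments with Godeaux--Serre
varieties can be repeated with control of the bad primes. We do this for the
torsion in the N\'eron--Severi and Brauer groups and for the non-algebraic
classes of Atiyah and Hirzebruch.

\section{The construction}

For a finite group $G$ let $\E_kG$ be the $k$-skeleton of a contractible free
$G$-complex with finitely many cells in each dimension. A $G$-space $Y$ has
\emph{coindex at least $k$} if there is a $G$-map $\E_kG\to Y$. Every free
$G$-complex of dimension at most $k$ then maps equivariantly to $Y$, since it
maps equivariantly to $\E_kG$.

Fix an integer $N>1$. An action on a scheme will be called free if it is free on
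geometric points of every characteristic. By a \emph{$(G,k)$-scheme} we mean a
non-empty smooth projective $\Z[1/N]$-scheme $Y$ with a free $G$-action such that
each connected component of $Y(\C)$ is $G$-stable, simply connected and of
coindex at least $k$. We begin with the reduction to groups of prime order. It
uses the coinduction device familiar from Serre's work on cohomological
dimension \cite{Se71}.

\begin{lemma}\label{Reduction}
Suppose that there is a $(\Z/p,k)$-scheme for every prime $p$ dividing $|G|$.
Then there is a $(G,k)$-scheme with connected geometric fibres.
\end{lemma}
\begin{proof}
Let $C\subseteq G$ have prime order and let $Y$ be a $(C,k)$-scheme. In the Stein
factorisation $Y\to\Spec\Lambda\to\Spec\Z[1/N]$ the second map is finite and
\'etale. The group $C$ fixes the complex points of $\Spec\Lambda$ and so acts
trivially on $\Lambda$. Let $Y_C$ be the Weil restriction of $Y$ from $\Lambda$
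to $\Z[1/N]$. It is smooth and projective, and each of its geometric fibres is
the product of the connected components of the corresponding fibre of $Y$, with
the diagonal action. Thus $Y_C$ is a $(C,k)$-scheme with connected geometric
fibres.

Now let $Y'_C$ be the scheme of maps $f\colon G\to Y_C$ with $f(cx)=cf(x)$ for
$c\in C$. It is isomorphic to $Y_C^{[G:C]}$, and $G$ acts on it by right
translation. Evaluation at $1$ is $C$-equivariant, so $C$ acts freely on $Y'_C$.
A $G$-map $\E_kG\to Y'_C(\C)$ is the same thing as a $C$-map
$\E_kG\to Y_C(\C)$, and one exists because $\E_kG$ is a free $C$-complex of
dimension $k$. The product of the $Y'_C$ over all subgroups of prime order has
the required properties.
\end{proof}

The inverted primes are dealt with by a variant of Godeaux's example.

\begin{lemma}\label{Diagonal}
If the prime $p$ divides $N$, there is a $(\Z/p,k)$-scheme for every $k$.
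\end{lemma}
\begin{proof}
Choose a power $q=pc$ of $p$ with $d:=q-1-c\ge\max(k,2)$, and let $\zeta$ be a
primitive $q$-th root of unity. The ring $\Lambda:=\Z[1/N,\zeta]$ is finite and
\'etale over $\Z[1/N]$. Define $Y\subseteq\PP^{q-1}_\Lambda$ by
\[
\sum_{j\in\Z/q}\zeta^{ij}x_j^p=0,\qquad 0\le i<c.
\]
Every $c\times c$ minor of $(\zeta^{ij})$ is a Vandermonde determinant in
distinct $q$-th roots of unity, and hence a unit of $\Lambda$. A geometric point
of $Y$ therefore has more than $c$ non-zero coordinates, and the Jacobian matrix
$(p\zeta^{ij}x_j^{p-1})$ has rank $c$ there. So $Y$ is a smooth complete
intersection of relative dimension $d$.

Let a generator of $\Z/p$ multiply $x_j$ by $\zeta^{cj}$. The non-zero
coordinates of a fixed point of $\PP^{q-1}$ have indices in one residue class
modulo $p$, so there are at most $c$ of them. Hence the action on $Y$ is free.

For each embedding of $\Lambda$ in $\C$, the pair formed by $\PP^{q-1}(\C)$ and
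the corresponding fibre of $Y$ is $d$-connected by the Lefschetz theorem. In
particular the fibre is simply connected. The constant map from $\E_k(\Z/p)$ to a
fixed point of $\PP^{q-1}(\C)$ is equivariant, and it can be deformed
equivariantly into the fibre, one orbit of cells at a time.
\end{proof}

For the other primes we need some facts about moduli of abelian varieties. Let
$F$ be a totally real number field with ring of integers $\OO$, let $n\ge3$ be an
integer divisible by every prime that ramifies in $F$, and put $R:=\OO/n\OO$. For
$g\ge2$ we write
\[
\Gamma_g:=\ker\bigl(\SL_g(\OO)\to\SL_g(R)\bigr),\qquad
\Theta_g:=\ker\bigl(\Sp_{2g}(\OO)\to\Sp_{2g}(R)\bigr),
\]
and we let $\iota\colon\SL_g\to\Sp_{2g}$ be the embedding
$x\mapsto\diag(x,{}^tx^{-1})$. The group $\Sp_{2g}(\OO)$ acts on the product
$\sH_g$ of $[F:\Q]$ Siegel half spaces of degree $g$, and $\Theta_g$ acts freely.

Let $M_g$ be the moduli scheme over $\Z[1/n]$ of principal level $n$ attached to
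the lattice $\OO^{2g}$ with the trace of the standard symplectic form. It
parametrises polarised abelian schemes of dimension $g[F:\Q]$ with an action of
$\OO$ and a level structure, the latter being in particular an $\OO$-linear
isomorphism from $R^{2g}$ to the $n$-torsion. The group $\Sp_{2g}(R)$ acts on
$M_g$ by changing the level structure. We shall use the following results. The
compactification is due to Faltings and Chai \cite[IV.6.7, V.5.8]{FC} for $F=\Q$,
which is the only case needed when two primes are inverted, and to Lan
\cite[6.4.1.1, 6.4.3.4, 7.3.1.4, 7.3.3.4]{La} in general.
\begin{itemize}
\item Each connected component of $M_g(\C)$ is stable under $\Sp_{2g}(R)$ and
isomorphic to $\Theta_g\backslash\sH_g$. The subgroup $\iota(\SL_g(R))$ acts on
it through the natural action of $\Sp_{2g}(\OO)/\Theta_g$. (The components are
the translates of one of them by the similitudes $\diag(1_g,a1_g)$ with
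$a\in(\Z/n)^\times$, and these commute with the image of $\iota$.)

\item $M_g$ is the complement of a relative normal crossings divisor in a smooth
projective $\Z[1/n]$-scheme $\Mbar_g$. The universal abelian scheme extends to a
semi-abelian scheme $\sA\to\Mbar_g$ with an action of $\OO$.

\item $\Mbar_g$ can be chosen so that the action of $\Sp_{2g}(R)$ extends to it.
One takes smooth projective cone decompositions of level one. They remain smooth
at level $n$, where the lattices are merely rescaled by $n$.

\item Since $F$ has a real place, $\Theta_g$ is generated by the
$\Sp_{2g}(\OO)$-conjugates of the matrices
$u_b:=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b$
symmetric and divisible by $n$. For $g\ge3$, $\Gamma_g$ is generated by the
$\SL_g(\OO)$-conjugates of the elementary matrices $e_{ij}(na)$, $a\in\OO$. This
is the theorem of Bass, Milnor and Serre
\cite[Thm~3.6, Cor.~4.3, Thm~12.4]{BMS}.
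\end{itemize}
The first part of the next lemma is known (cf.\ \cite{Sa}); we include the short
argument.

\begin{lemma}\label{Moduli}
\leavevmode
\begin{enumerate}
\item Every connected component of $\Mbar_g(\C)$ is simply connected.
\item Let $\gamma\in\Sp_{2g}(R)$ have prime order $p$ and suppose that it fixes a
geometric point of $\Mbar_g$. Then there is a monic polynomial $P\in\OO[T]$, all
of whose roots are $p$-th roots of unity, which is congruent to the
characteristic polynomial of $\gamma$ modulo every prime $\mathfrak l$ of $\OO$
dividing $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be a component of $\Mbar_g(\C)$. The group $\Theta_g$ is the fundamental
group of a dense Zariski open subset of $Y$ and so maps onto $\pi_1(Y)$. Let $b$
be symmetric, divisible by $n$ and totally positive definite. The map
$z\mapsto(\log z/2\pi i)\,b$ from the punctured unit disc to
$\Theta_g\backslash\sH_g$ extends holomorphically to the Baily--Borel
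compactification. It therefore extends to $Y$, which is proper and birational to
that compactification. Hence $u_b$ is trivial in $\pi_1(Y)$, and by translating
the disc we see that the same is true of its $\Sp_{2g}(\OO)$-conjugates. Any
symmetric matrix divisible by $n$ is a difference of two such $b$, and (i)
follows.

Let now $x$ be a geometric point fixed by $\gamma$. As $\gamma$ changes only the
level structure, the action of $\langle\gamma\rangle$ on $M_g$ lifts to the
universal abelian scheme, compatibly with the polarisation and with $\OO$. Since
$\Mbar_g$ is normal the lift extends to $\sA$ \cite[I.2.7]{FC}. It induces an
$\OO$-linear automorphism $\sigma$ of the semi-abelian variety $\sA_x$, and
$\sigma^p=1$.

Let $S$ be the strict henselisation of $\Mbar_g$ at $x$ and $K$ its function
field. Extend the action of $\gamma$ on $K$ to an algebraic closure. For each
prime $\ell\mid n$ we obtain an $\OO$-linear automorphism $\tau$ of the
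$\ell$-adic Tate module of $\sA_K$. Through the level structure its reduction
modulo a prime $\mathfrak l\mid\ell$ is $\gamma^{\pm1}$, and $\gamma$ and
$\gamma^{-1}$ have the same characteristic polynomial. The $\ell$-power roots of
unity are fixed by $\gamma$, because $\gamma$ acts trivially on the residue field
of $S$. Hence $\tau$ preserves the polarisation pairing.

Let $V$ be the rational Tate module and $D$ the maximal torus of $\sA_x$. The
$\ell$-power torsion points of $\sA_x$ lift uniquely to sections over $S$. This
gives submodules
\[
V_\ell(D)\subseteq V_\ell(\sA_x)\subseteq V,
\]
on which $\tau$ acts through $\sigma$. They are each other's orthogonal
complements by Grothendieck's orthogonality theorem
\cite[Exp.~IX, 2.4, 5.2]{SGA7}, applied to a discrete valuation ring of $K$ that
dominates $S$. So $V/V_\ell(\sA_x)$ is dual to $V_\ell(D)$. The characteristic
polynomial $P$ of $\tau$ over $F\otimes\Q_\ell$ is thus the product of that of
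$\sigma$ on $V_\ell(\sA_x)$ and that of $\sigma^{-1}$ on $V_\ell(D)$. Its roots
are $p$-th roots of unity.

For $a\in\OO$ the $\Q_\ell$-trace of $a\sigma^i$ on either of these two modules
is an integer independent of $\ell$. As the trace form of $F$ is non-degenerate,
the trace of $\sigma^i$ over $F\otimes\Q_\ell$ is an element of $F$ independent
of $\ell$. Therefore $P$ lies in $\OO[T]$ and does not depend on $\ell$, which
proves (ii).
\end{proof}

It remains to bound the coindex from below. Let $\Gamma$, $\SL(\OO)$ and $\SL(R)$
be the unions over $g$ of $\Gamma_g$, $\SL_g(\OO)$ and $\SL_g(R)$. As $R$ is
finite, $\SL_g(R)$ is generated by elementary matrices. It is thus a quotient of
$\SL_g(\OO)$, and it is perfect for $g\ge3$. The first assertion below, and the
use of affine groups in its proof, come from the theory of excision in
$K$-theory \cite{Cha,Su}.

\begin{lemma}\label{Congruence}
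The group $\SL(R)$ acts trivially on $H_*(\Gamma,\Z[1/n])$, and
$H_1(\Gamma,\Z[1/n])=0$.
\end{lemma}
\begin{proof}
We use coefficients in $\Z[1/n]$. The inclusion $(n\OO)^g\subseteq\OO^g$ is a
homology isomorphism. By the Hochschild--Serre spectral sequence so is
\[
\Gamma_g\ltimes(n\OO)^g\subseteq\Gamma_g\ltimes\OO^g.
\]
Conjugation by an element of $\OO^g$ maps $\Gamma_g$ into the smaller group. In
the larger group this map is conjugate to the inclusion, so the two induce the
same map to the homology of the smaller group, which is a subgroup of
$\Gamma_{g+1}$. Hence the matrices $e_{i,g+1}(a)$ with $a\in\OO$ fix the image of
$H_*(\Gamma_g)$ in $H_*(\Gamma)$. By symmetry so do the $e_{g+1,i}(a)$, and
together these matrices generate $\SL_{g+1}(R)$. Letting $g$ grow gives the first
assertion. The second follows from the generators of $\Gamma_g$ recalled above
and the identity $e_{ij}(na)^n=[e_{il}(n),e_{lj}(na)]$ for distinct $i$, $j$
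and~$l$.
\end{proof}

The next lemma turns homological information into an equivariant map.

\begin{lemma}\label{Obstruction}
Let $C$ be a group of prime order $p$ and $Z\to W$ a $C$-map. Suppose that $W$ is
simply connected, that $Z$ is connected and that $H_i(Z,\Z_{(p)})=0$ for
$0<i\le k+1$. Then $W$ has coindex at least $k$.
\end{lemma}
\begin{proof}
Let $f\colon Z_{hC}\to\B C$ and $W_{hC}\to\B C$ be the Borel constructions. We
need a section of the second over the $k$-skeleton. For every $C$-module $\pi$
and $0<j\le k+1$ the maps
\begin{equation}\label{Comparison}
H^j(C,\pi)\longrightarrow H^j(C,\pi\otimes\Z_{(p)})
\xrightarrow{\ f^*\ }H^j(Z_{hC},\pi\otimes\Z_{(p)})
\end{equation}
are bijective. For the first this holds because the groups are killed by $p$, and
for the second it follows from the Serre spectral sequence.

Let $W_i\to\B C$ be the fibrewise Postnikov tower of $W_{hC}$, so that
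$W_1=\B C$. Let $W'_i$ be the fibrewise localisation of $W_i$ at $p$ (cf.\
\cite{BK}). The given map provides compatible lifts $t_i\colon Z_{hC}\to W'_i$ of
$f$. We construct, for $1\le i\le k$, sections $s_i$ of $W_i$ such that the image
of $s_if$ in $W'_i$ is homotopic to $t_i$ over $\B C$.

Suppose that $s_i$ is given with $i<k$, and put $\pi:=\pi_{i+1}(W)$. The
obstruction to lifting $s_i$ lies in $H^{i+2}(C,\pi)$. Its image under
\eqref{Comparison} is the obstruction to lifting $t_i$, which is zero, so $s_i$
has a lift. The difference between the image of this lift and $t_{i+1}$ lies in
$H^{i+1}(Z_{hC},\pi\otimes\Z_{(p)})$. By \eqref{Comparison} it can be removed by
changing the lift, and this gives $s_{i+1}$. Finally the fibre of $W_{hC}\to W_k$
is $k$-connected, so $s_k$ lifts to $W_{hC}$ over the $k$-skeleton.
\end{proof}

\begin{proposition}\label{Coindex}
Let $h\ge3$ and let $\rho\in\SL_h(R)$ have prime order $p$ not dividing $n$. For
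every $k$ there are $m\ge1$ and $g\ge mh$ such that each component of
$\Mbar_g(\C)$ has coindex at least $k$ for the group generated by
\[
\gamma:=\iota(\rho^{\oplus m}\oplus1_{g-mh}).
\]
\end{proposition}
\begin{proof}
Put $C:=\Z/p$ and $L:=\E_{k+2}C/C\subseteq\B C$. We first choose $m$ so that the
map $L\to\B\SL(R)^+$ defined by $\rho^{\oplus m}$ is null-homotopic, where $+$ is
Quillen's construction. The spaces $B_r:=\B\SL_r(R)^+$ are simply connected for
$r\ge3$. Suppose that the map $\B C\to B_r$ given by a representation $\rho'$ is
null-homotopic on the $(j-1)$-skeleton; this is automatic for $j=2$. Let
$o\in H^j(C,\pi_j(B_r))$ be the obstruction class of a null-homotopy. Block sum
gives a map $B_r^p\to B_{pr}$. The $p$ block inclusions are conjugate in
$\SL_{pr}(R)$, so they induce one and the same homomorphism $\mu$ on $\pi_j$.
Using the given null-homotopy in each factor, we find that the obstruction class
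for $\rho'^{\oplus p}$ is $p\,\mu(o)=0$. The map given by $\rho'^{\oplus p}$ is
therefore null-homotopic on the $j$-skeleton. By induction a suitable power $m$
of $p$ will do.

Let $\Delta\subseteq\SL(\OO)$ be the inverse image of the group generated by
$\rho^{\oplus m}$, so that $\Delta/\Gamma=C$. Our next aim is a $C$-map
$Z\to\E\Delta/\Gamma$ with $Z$ as in Lemma~\ref{Obstruction}. The homotopy fibre
$A$ of $\B\SL(R)\to\B\SL(R)^+$ is acyclic, and by the choice of $m$ the map
$L\to\B\SL(R)$ lifts to $A$. Let $U\to A$ and $U_L\to L$ be the pullbacks of the
fibration
\[
\B\Gamma\longrightarrow\B\SL(\OO)\longrightarrow\B\SL(R).
\]
There are maps $U_L\to U$ and $U_L\to\B\Delta$, the second one over $\B C$.

By Lemma~\ref{Congruence} and the acyclicity of $A$, the map $\B\Gamma\to U$ is an
isomorphism on $\Z[1/n]$-homology, and $H_1(U,\Z[1/n])=0$. Attach $2$-cells to
$U$ so as to obtain a simply connected space $U'$. The class in $H_2(U',U)$ of
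each new cell, multiplied by a suitable power of $n$, comes from
$H_2(U')=\pi_2(U')$. Attach a $3$-cell along each of these spherical classes. The
result is a simply connected space $U''$ with $H_*(U'',U;\Z[1/n])=0$.

Let $\Phi$ be the homotopy fibre of $\B\Gamma\to U''$. It is connected, and we
claim that it is $\Z[1/n]$-acyclic. If its reduced homology with these
coefficients vanishes below degree $j$, the Serre spectral sequence gives an
exact sequence
\[
H_{j+1}(\B\Gamma)\to H_{j+1}(U'')\to H_j(\Phi)\to H_j(\B\Gamma)\to H_j(U'').
\]
The two outer maps are bijective, so $H_j(\Phi)=0$ and the claim follows.

Now let $\overline Z$ be the homotopy fibre of $U_L\to U''$. The homotopy fibre of
$\overline Z\to L$ is $\Phi$. Let $Z\to\overline Z$ be the $C$-covering induced by
$\overline Z\to\B\Delta$. Then $Z$ maps equivariantly to $\E\Delta/\Gamma$. It
also maps to the $(k+1)$-connected space $\E_{k+2}C$ with homotopy fibre $\Phi$.
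As $p\nmid n$, it follows that $Z$ is connected and that $H_i(Z,\Z_{(p)})=0$ for
$0<i\le k+1$.

Attach free $C$-orbits of $2$-cells to $\E\Delta/\Gamma$ so as to obtain a simply
connected $C$-complex $W$. Lemma~\ref{Obstruction} gives a $C$-map $\E_kC\to W$.
If we use the bar construction for $\E\Delta$, then $\E\Delta/\Gamma$ is the
increasing union of the subcomplexes $\E\Delta_g/\Gamma_g$, where $g\ge mh$ and
$\Delta_g:=\Delta\cap\SL_g(\OO)$. Since $\E_kC$ is compact, for some $g$ its image
lies in a $C$-subcomplex $W_0$ obtained from $\E\Delta_g/\Gamma_g$ by attaching
free orbits of $2$-cells.

Let $Y$ be a component of $\Mbar_g(\C)$ for this $g$. The group $\Delta_g$ acts
through $\iota$ on the contractible space $\sH_g$, so there is a $\Delta_g$-map
$\E\Delta_g\to\sH_g$. It induces a $C$-map
\[
\E\Delta_g/\Gamma_g\longrightarrow\Theta_g\backslash\sH_g\subseteq Y.
\]
By Lemma~\ref{Moduli}(i) this extends equivariantly over the $2$-cells of $W_0$.
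Composing with $\E_kC\to W_0$ finishes the proof.
\end{proof}

We can now prove the main result. Its first two conditions do not involve the
group.

\begin{theorem}\label{Main}
Let $G$ be a finite group, $k$ a positive integer and $N>1$. Assume that one of
the following holds.
\begin{enumerate}
\item $N$ is divisible by two different primes.
\item $N$ is a prime $\ell$, and there is a totally real number field which is
unramified outside $\ell$ and has at least two primes above $\ell$.
\item $N$ is a prime $\ell$, and for each prime $p\ne\ell$ dividing $|G|$ the
classes of $-1$ and $\ell$ generate a proper subgroup of $\F_p^\times$.
\end{enumerate}
Then there are a smooth projective $\Z[1/N]$-scheme $X$ and a finite \'etale
$G$-covering $Y\to X$ with the following properties. The manifold $Y(\C)$ and all
geometric fibres of $Y$ are connected and simply connected, so that $G$ is the
fundamental group of $X(\C)$ and the \'etale fundamental group of every geometric
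fibre of $X$. Moreover, the classifying map $X(\C)\to\B G$ has a homotopy section
over the $k$-skeleton.
\end{theorem}
\begin{proof}
We claim that there is a $(\Z/p,k)$-scheme for every prime $p$ dividing $|G|$. By
Lemma~\ref{Diagonal} we may assume that $p\nmid N$. Put $n:=N^2$, and let $F$ be
the given field in case (ii) and $\Q$ otherwise. We shall choose $\rho$ and take
$g$ and $\gamma$ as in Proposition~\ref{Coindex}. By that proposition and
Lemma~\ref{Moduli}(i), $\Mbar_g$ is then a $(\Z/p,k)$-scheme provided that $\gamma$
has no fixed point. So it suffices to show that there is no polynomial $P$ as in
Lemma~\ref{Moduli}(ii). Note that the $p$-th roots of unity remain distinct modulo
any prime dividing $n$.

In cases (i) and (ii) there are distinct primes $\mathfrak a$ and $\mathfrak b$ of
$\OO$ dividing $n$. The ring $R$ is a product of local rings. Let
$\rho\in\SL_{2p}(R)$ be the permutation matrix of two disjoint $p$-cycles in the
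factor belonging to $\mathfrak a$, and the identity in the other factors. Modulo
$\mathfrak b$ we would have $P\equiv(T-1)^{2g}$, which forces $P=(T-1)^{2g}$. This
is impossible, since $\gamma$ has an eigenvalue different from $1$ modulo
$\mathfrak a$.

In case (iii) we have $p\ge5$. Take a monic irreducible factor over $\Z_\ell$ of
the $p$-th cyclotomic polynomial. Let $\rho$ be the reduction modulo $n$ of the sum
of $p$ copies of its companion matrix; it has order $p$ and determinant $1$. The
eigenvalues of $\gamma$ modulo $\ell$ that differ from $1$ are the
$\zeta^{\pm\ell^j}$, for some primitive $p$-th root of unity $\zeta$. By assumption
these are some but not all of the primitive $p$-th roots. On the other hand $P$
lies in $\Z[T]$, so either all or none of them are roots of $P$. This proves the
claim.

Lemma~\ref{Reduction} now gives a $(G,k)$-scheme $Y$ with connected geometric
fibres. As $Y$ is projective and the action is free, $X:=Y/G$ is projective and
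$Y\to X$ is finite and \'etale. Hence $X$ is smooth over $\Z[1/N]$. The
specialisation map of \'etale fundamental groups is surjective for a smooth proper
morphism, so all geometric fibres of $Y$ are simply connected. A $G$-map
$\E_kG\to Y(\C)$ descends to the required section.
\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}
\item Condition (ii) holds whenever a real subfield $F_0$ of $\Q(\zeta_\ell)$ has
class number greater than $1$. The prime of $F_0$ above $\ell$ is generated by the
norm of $1-\zeta_\ell$, so it splits completely in the Hilbert class field. That
field is totally real and unramified outside $\ell$. This applies to $\ell=163$,
whose cubic subfield has class number $4$. For $\ell=229$ one may simply take the
field defined by $T^3-4T+1$, which has discriminant $229$.

\item The theorem does not say whether every finite group occurs over
$\Z[1/\ell]$ for every $\ell$. For $\ell=2$, for instance, condition (iii) allows
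the primes $17$ and $31$ to divide $|G|$, but not $3$, $5$ or $7$. Over $\Z$ the
method gives nothing, as it depends on a level structure.

\item The dimension of $X$ is very large, and the use of compactness in
Proposition~\ref{Coindex} gives no bound for it. If only the fundamental group is
wanted one can omit that proposition and take $\gamma=\iota(\rho)$. Over a field
one would go on to cut $X$ down to a surface, but hyperplane sections would in
general introduce new bad primes.
\end{enumerate}
\end{remark}

\section{Applications}

In this section $N$ satisfies condition (i) or (ii) of Theorem~\ref{Main}; one may
think of $N=6$ or $N=163$. All schemes have connected geometric fibres.

\begin{proposition}\label{Summand}
\leavevmode
\begin{enumerate}
\item Let $X$ be as in Theorem~\ref{Main}. For every $G$-module $Q$ and every
$i<k$, the map $H^i(G,Q)\to H^i(X(\C),Q)$ is split injective.
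\item Let $A$ be a finite abelian group. There are smooth projective
$\Z[1/N]$-schemes $X$ and $X'$ such that $A$ is the torsion subgroup of the
N\'eron--Severi group of $X_\C$ and a direct summand of the Brauer group of
$X'_\C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Restriction from $\B G$ to its $k$-skeleton is bijective on $H^i$ for $i<k$, and
it factors through $H^i(X(\C),Q)$. This proves (i).

The torsion of the N\'eron--Severi group is that of $H^2(X(\C),\Z)$, which is dual
to the torsion of $H_1(X(\C),\Z)$. So for $X$ we may take $G=A$. For $X'$ take
$G=A\times A$ and $k=4$. The Brauer group of $X'_\C$ is the sum of a divisible
group and the torsion of $H^3(X'(\C),\Z)$. By (i) the latter has
$H^3(G,\Z)\cong\operatorname{Hom}(\bigwedge^2G,\Q/\Z)$ as a direct summand.
Finally $A\otimes A$, and hence $A$, is a direct summand of $\bigwedge^2G$.
\end{proof}

For the last result we recall the obstruction of Atiyah and Hirzebruch \cite{AH}.
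On a smooth projective complex variety, the Milnor operation $Q_1$, of degree
$2p-1$, annihilates the reduction modulo $p$ of every algebraic class. The same is
true in \'etale cohomology over an algebraically closed field of characteristic
different from $p$ (cf.\ \cite[\S2]{CS}). We use their cohomology class; what is new
is that the bad primes do not depend on $p$.

\begin{theorem}
For every prime $p$ there is a smooth projective $\Z[1/N]$-scheme $X$ such that
$H^4(X(\C),\Z)$ contains a non-algebraic class of order $p$. For every prime
$q\nmid Np$, the group $H^4(X_{\overline\F_q},\Z_p(2))$ contains a class of order
$p$ which is not a $\Z_p$-linear combination of algebraic classes.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{Main} with $G=(\Z/p)^3$ and $k=2p+4$. Let $x_1,x_2,x_3$ be the
standard basis of $H^1(G,\F_p)$, let $y_i\in H^2(G,\F_p)$ be the Bockstein of
$x_i$, and let $u\in H^4(G,\Z)$ be the integral Bockstein of $x_1x_2x_3$. The
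operation $Q_1$ is a derivation with $Q_1x_i=y_i^p$ and $Q_1y_i=0$. Its value on
the reduction of $u$ is therefore
\[
\sum_{i<j}\pm\,(y_i^py_j-y_iy_j^p)\,x_l\in H^{2p+3}(G,\F_p),
\]
where $\{i,j,l\}=\{1,2,3\}$, and this is not zero. By
Proposition~\ref{Summand}(i) it remains non-zero on $X(\C)$. The image of $u$ thus
has order $p$ and is not algebraic.

For $q\nmid Np$, smooth and proper base change identifies the cohomology of
$X_{\overline\F_q}$, with coefficients in $\Z_p$ or $\F_p$, with that of $X(\C)$.
The identification is compatible with $Q_1$. After a choice of generator of
$\Z_p(2)$, the class corresponding to $u$ has the stated property.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} V. A. Abrashkin, \emph{Modular representations of the Galois group of
a local field, and a generalization of the Shafarevich conjecture}, Math.
USSR-Izv. \textbf{35} (1990), 469--518.

\bibitem{AH} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex
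manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence
subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$}, Publ. Math.
IH\'ES \textbf{33} (1967), 59--137.

\bibitem{Ba} G. Bassan, \emph{Finite group schemes as fundamental group schemes of
smooth projective varieties}, arXiv:2608.27246.

\bibitem{BMP} F. Bernasconi, G. Martin and Zs. Patakfalvi, \emph{On surfaces with
smooth projective models over $\Z$}, arXiv:2601.13277.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and
localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Cha} R. Charney, \emph{A note on excision in $K$-theory}, in Algebraic
$K$-theory, number theory, geometry and analysis, Lecture Notes in Math. 1046,
Springer, 1984, 47--54.

\bibitem{Che} P. Chenal, \emph{A proper arithmetic surface with infinite \'etale
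fundamental group}, arXiv:2610.05972.

\bibitem{CS} J.-L. Colliot-Th\'el\`ene and T. Szamuely, \emph{Autour de la
conjecture de Tate \`a coefficients $\Z_\ell$ pour les vari\'et\'es sur les corps
finis}, in The geometry of algebraic cycles, Clay Math. Proc. 9, 2010, 83--98.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties},
Springer, 1990.

\bibitem{Fo} J.-M. Fontaine, \emph{Sch\'emas propres et lisses sur $\Z$}, in
Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan
Book Agency, 1993, 43--56.

\bibitem{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie
alg\'ebrique (SGA~7~I)}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem{La} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura
varieties}, London Math. Soc. Monographs 36, Princeton University Press, 2013.

\bibitem{Sa} G. K. Sankaran, \emph{Fundamental group of locally symmetric
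varieties}, Manuscripta Math. \textbf{90} (1996), 39--48.

\bibitem{Sc} S. Schr\"oer, \emph{There is no Enriques surface over the integers},
Ann. of Math. (2) \textbf{197} (2023), 1--63.

\bibitem{Se58} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en
caract\'eristique $p$}, in Symposium internacional de topolog\'ia algebraica,
Mexico City, 1958, 24--53.

\bibitem{Se71} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in Prospects in
mathematics, Ann. of Math. Studies 70, Princeton University Press, 1971, 77--169.

\bibitem{Su} A. A. Suslin, \emph{Excision in integer algebraic $K$-theory}, Proc.
Steklov Inst. Math. \textbf{208} (1995), 255--279.
\end{thebibliography}
\end{document}
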